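\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\Gtwo}{\mathrm{G}_2}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Span}{span}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title[Dupin hypersurfaces with $(g,m)=(6,2)$ and $(4,2)$]{Classification of compact Dupin hypersurfaces in spheres with $(g,m)=(6,2)$ and $(4,2)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

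\begin{abstract}
We classify the compact embedded hypersurfaces in spheres which have $g=6$ or $g=4$ principal curvatures, all of multiplicity $m=2$. The principal curvatures are not assumed to be constant. In each case the hypersurfaces form, up to Lie sphere transformations, one explicit one-parameter family which starts at the homogeneous isoparametric hypersurface. The homogeneity of isoparametric hypersurfaces with $(g,m)=(6,2)$, due to Miyaoka, is a special case.
\end{abstract}

\maketitle

\section*{Introduction}

Our aim is to prove the classification below. For $g\in\{4,6\}$ and $0\le t<1$ define a four-form on $\R^{g+1}$ by
\[
\Psi_t=t\,dx_1\wedge\dots\wedge dx_4\quad(g=4),\qquad
\Psi_t=-\tfrac{1+t^2}{4}\,\omega\wedge\omega+\tfrac{\sqrt{1-t^2}}{2}\,\re\Omega\wedge dx_7\quad(g=6),
\]
where $\omega$ and $\Omega$ are the K\"ahler form and the complex volume form of $\C^3\subset\R^7$. Let $e\in\R^{2g+2,2}$ satisfy $\la e,e\ra=-1$, and let $\pi_t:\Lambda^2\R^{g+1}\to e^\perp$ be a linear map with $\la\pi_tX,\pi_tX\ra=|X|^2+\Psi_t(X\wedge X)$. Then
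\[
Z(t)=\{[e+\pi_t(u\wedge v)]: u,v\in\R^{g+1}\text{ orthonormal}\}
\]
lies in the Lie quadric of oriented spheres of $\Sph^{2g+1}$. Let $M_t$ be the envelope of this family of spheres, i.e., the Legendre submanifold formed by the lines of the quadric which meet $Z(t)$ orthogonally.

\begin{theorem*}
Let $g\in\{4,6\}$ and let $M\subset\Sph^{2g+1}$ be a compact, connected, embedded hypersurface which at every point has $g$ distinct principal curvatures, each of multiplicity two. Then $M$ is Lie equivalent to $M_t$ for exactly one $t\in[0,1)$.

Conversely, every $M_t$ is Lie equivalent to such a hypersurface. The member $M_0$ is the homogeneous isoparametric hypersurface, and no other member is Lie equivalent to an isoparametric hypersurface.
\end{theorem*}

By the Codazzi equation these hypersurfaces are proper Dupin. Thorbergsson \cite{th} proved that a compact proper Dupin hypersurface has $g\in\{1,2,3,4,6\}$, and for $g=6$ the multiplicities are all $1$ or all $2$ by Grove and Halperin \cite{gh}. For $g\le3$ each such hypersurface is Lie equivalent to an isoparametric one. Cecil and Ryan conjectured the same for all $g$. This was disproved by Pinkall and Thorbergsson \cite{pt}, who deformed the hypersurfaces of Clifford type, and by Miyaoka and Ozawa \cite{mo}, whose examples lie in $\Sph^7$. The classification for $g=4$ and $g=6$ has since been a basic problem of the subject, see \cite{ce2,ce3}. Neither construction applies to the multiplicities of our theorem, and the $M_t$ with $t>0$ appear to be new. For $g=4$ they arise by applying the idea of \cite{pt}, which is to take a linear image of a focal submanifold, to a Grassmannian.

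\smallskip

For constant principal curvatures the case $(g,m)=(6,1)$ was settled by Dorfmeister and Neher \cite{dn} and the case $(6,2)$ by Miyaoka \cite{mi}. Siffert \cite{si} reproved the first result by classifying the isospectral pencils of focal shape operators. Qian and Tang \cite{qt} reproved the second one by showing that an eigenbundle of Euler number three makes the isospectral family rigid. We exploit the same Euler number. In our setting, however, the spectrum varies, and no pointwise argument can give rigidity: every small Hermitian perturbation of the homogeneous family still has double eigenvalues. Isospectrality is replaced by a global result, Theorem~\ref{linear}, according to which the eigenvalues are \emph{linear} functions of the normal vector. None of the classification results just mentioned is used. The case $m=1$ is not treated here.

\smallskip

Section~\ref{s1} is devoted to Theorem~\ref{linear}. In Section~\ref{s2} we deduce that $M$ is a complex flag manifold and then that it is one of the $M_t$. The Appendix shows that all $t\in[0,1)$ occur and that they give inequivalent hypersurfaces.

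\section{The families of focal shape operators}\label{s1}

Throughout, $M$ is as in the theorem and $n=2g$. By \cite{ccj}, $M$ is real analytic. After two preparatory subsections we construct in Subsection~\ref{s13} a substitute for the Cartan--M\"unzner polynomial, which is applied to the shape operators in Subsection~\ref{s14}.

\subsection{The wave front}\label{s11}
We refer to \cite{ce1} for Lie sphere geometry. Let $V=\R^{n+2}\oplus\C$ carry the form $q(x,z)=|x|^2-|z|^2$. The Lie quadric $Q=\{q=0\}\subset\PP(V)$ is doubly covered by $\Sph^{n+1}\times\Sph^1$. Write the points of the unit tangent bundle $\Lambda$ of $\Sph^{n+1}$ as $\zeta=x+i\nu$, and put $\gamma_\zeta(\theta)=\re(e^{-i\theta}\zeta)$. The vectors $(\gamma_\zeta(\theta),e^{i\theta})$ span an isotropic plane $L_\zeta$, i.e., a line of $Q$.

A unit normal field embeds $M$ in $\Lambda$. The \emph{wave front} $W$ is the union of the lines $L=L_\zeta$ with $\zeta\in M$. We use the same letter for its preimages in $V$ and in $\Sph^{n+1}\times\Sph^1$. Let $\cot\theta_i$ be the principal curvatures, where $\theta_i<\theta_{i+1}$ and $\theta_{i+g}=\theta_i+\pi$. Let $D_i$ be the curvature distributions and $K_i\in L$ the curvature spheres, given by $\theta=\theta_i$. The following facts are standard.

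\begin{enumerate}
\item[(a)] $L^\perp/L=\bigoplus D_i$. If $k$ is a section of $L$ and $Y\in D_i$, then $dk(Y)\equiv[k,K_i]\,Y$ modulo $L$, up to a nonzero factor independent of $k$. Here $[\,,]$ is an area form on $L$.
\item[(b)] The leaves of $D_i$ are the fibres of a $2$-sphere bundle $M\to Z_i$, and $K_i$ immerses $Z_i$ in $Q$ as a spacelike submanifold of codimension four.
\item[(c)] For $K\in Z_i$ let $N(K)\subset V$ be the orthogonal complement of $K$ and its first derivatives. Then $N(K)/K$ is a Lorentz space of dimension four. The leaf over $K$ consists of the planes $\Span(K,w)$ with $w\in N(K)/K$ null.
\item[(d)] For $x\in N(K)$ put $S_x=\la x,d^2K\ra$, so that $-S_K$ is the metric of $Z_i$. On $\Span(K,w)$ the form $S_x$ is degenerate exactly at $x=K_j$, $j\ne i$, and there its kernel is $dK(D_j)$.
\end{enumerate}

Choose a complement $N_0$ of $K$ in $N(K)$. For $w\in N_0$ the \emph{focal shape operator} $A_w$ is the symmetric operator which represents $S_w$. For null $w\neq0$ it has $g-1$ double eigenvalues $\lambda_j(w)$, and $K_j=w+\lambda_j(w)K$. By (a), the $D_j$ with $j\neq i$ are horizontal for the normal connection of $N(K)/K$.

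Away from the $K_i$ the parametrization of $W$ by $M\times\Sph^1$ is an immersion, and so is its complexification near a complexified line $L_\C$. Near $K\in Z_i$ we use tubular coordinates $(K',w)$, $w\in N_0(K')$. By (c) the corresponding branch of $W$ is
\begin{equation}\label{node}
\la w,w\ra=0,
\end{equation}
the product of $Z_i$ with an ordinary double point in four variables.

\begin{lemma}\label{sheets}
For each $i$ the map $(\zeta,\theta)\mapsto\gamma_\zeta(\theta)$, $\theta_i\le\theta\le\theta_{i+1}$, is a homeomorphism from the double mapping cylinder of $Z_i\leftarrow M\to Z_{i+1}$ onto $\Sph^{n+1}$. Thus $W$ is the union of $2g$ graphs $\theta=d_i(x)$. It has no singularities other than \eqref{node}. For $\zeta\notin M$ the equation $\theta=d_i(\gamma_\zeta(\theta))$ has a unique solution $s_i(\zeta)\in\R$, and $s=\sum_{i=1}^{2g}s_i$ is bounded and analytic on $\Lambda\setminus M$.
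\end{lemma}

\begin{proof}
By \eqref{node} the map is a local homeomorphism, also at the two ends. Hence it is a covering, and therefore a homeomorphism.

The functions $d_i$ are $1$-Lipschitz, so $\theta-d_i(\gamma_\zeta(\theta))$ is nondecreasing. It vanishes on a nondegenerate interval only if $\zeta\in M$, and then the interval is $[\theta_i,\theta_{i+1}]$. Consequently no further branch of $W$ meets a line of $M$.

A line which does not belong to $M$ is transversal to the null hypersurface $W$ at smooth points. At a point of $Z_i$ its direction has a timelike normal component, so it meets \eqref{node} with multiplicity two. The Weierstrass preparation theorem now shows that $s$ is analytic.
\end{proof}

\subsection{Euler classes}\label{s12}
By Lemma~\ref{sheets}, $M$ is homotopy equivalent to the complement of two submanifolds of codimension three in a sphere. It is thus simply connected, and we can orient the $D_i$. Let $c_i\in H^2(M;\Z)$ be the Euler class of $D_i$ and $b_i\in H_2(M;\Z)$ the class of a leaf. For isoparametric hypersurfaces the next lemma goes back to M\"unzner \cite{mu} and Abresch, see \cite[Section 2]{qt}.

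\begin{lemma}\label{roots}
The $\pm c_i$, $1\le i\le g$, are the $2g$ roots of a root system of type $\mathrm B_2$ or $\Gtwo$, and the $\pm b_i$ are the coroots. Consecutive roots span lines at an angle $\pi/g$. Any two points of $M$ are joined by a chain of leaves of $D_i$ and $D_{i+1}$.
\end{lemma}

\begin{proof}
The Mayer--Vietoris sequence gives $H^k(M)=H^k(Z_i)\oplus H^k(Z_{i+1})$ for $0<k<n$, and likewise in homology. In particular $b_i,b_{i+1}$ is a basis of $H_2(M;\Z)$. Since $\la c_i,b_i\ra=2$, we have $H^*(M)=H^*(Z_i)\oplus c_iH^*(Z_i)$ over $\Q$. Comparing Poincar\'e polynomials gives $\chi(M)=2g$. Hence $c_1\cdots c_g\ne0$, and the binary form $F(c)=\la c^g,[M]\ra$ on $H^2(M;\R)$ is not zero.

A fibrewise antipodal map of $M\to Z_i$ induces a ring automorphism $r_i$ with fixed ring $H^*(Z_i)$. On $H^2$ it is the reflection $c\mapsto c-\la c,b_i\ra c_i$, and $F\circ r_i=-F$. The group generated by $r_i,r_{i+1}$ permutes the zero lines of $F$, which include the two distinct mirrors. It is therefore finite: this is clear if there is a third line, and otherwise the reflections commute. So it is dihedral, of order $2h$ say, and $h\le g$ because $F$ is anti-invariant. If $h<g$, its two basic invariants would vanish in $H^*(M)$ by the Mayer--Vietoris decomposition, and so would all polynomials of degree $g$. Thus $h=g$, and $F$ is the discriminant. Since the $b_i$ are primitive, all $c_i$ are roots of one root system, and consecutive ones are as claimed.

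As $TM$ is stably trivial, $\sum c_i^2=0$ in $H^4(M;\Q)$. The only quadratic expressions which annihilate the discriminant are the invariant ones. Identifying $H^2(M;\R)$ with $\C$, we obtain $\sum c_i^2=0$ as complex numbers. For $g=6$ this reads $3\Sigma=\Sigma'$, where $\Sigma$ and $\Sigma'$ are sums of three cube roots of unity, coming from the long and the short roots. Such a sum has modulus $0$, $\sqrt3$ or $3$, so both vanish. For $g=4$ it reads $2\Sigma+i\Sigma'=0$ with sums of two signs. In both cases the $g$ lines $\R c_i$ are distinct.

Finally, the chains of $g$ alternating leaves which start at a given point form a tower of sphere bundles. Integration over the fibres of $M\to Z_i$ acts on polynomials in $H^2$ as the operator $(1-r_i)/c_i$. The alternating product of $g$ such operators is nonzero on the product of the positive roots. So the endpoint map of the tower has nonzero degree and is onto.
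\end{proof}

We number the curvature spheres so that $c_1$ is short and $c_2$ is long. Then
\begin{equation}\label{cartan}
|\la c_2,b_1\ra|=g/2,\qquad|\la c_1,b_2\ra|=1.
\end{equation}

\subsection{The polynomial of the wave front}\label{s13}
Let $p_k=\sum_{j=1}^{2g}e^{ikd_j}$ for $k\ge1$. This function on $\Sph^{n+1}$ has parity $(-1)^k$. Let $\mathcal H_\ell$ denote the harmonic polynomials of degree $\ell$. We show that the components of $p_k$ of degree $\ell>k$ are very small, and then that they are zero.

\begin{lemma}\label{decay}
For fixed $r\ge1$ the component of $p_{\ell-2r}$ in $\mathcal H_\ell$ decays faster than any power of $\ell$.
\end{lemma}

\begin{proof}
We first determine the singularity of $s$ along $M$. The complexified branches of $W$ define a divisor near a complexified line $L_\C$ of $M$. Along $L_\C$ the differential of its equation takes values in the conormal line bundle with fibre $(L/k)\otimes k$ at $k$, which has degree zero. By \eqref{node} this differential has $g$ simple zeros. Hence the divisor has degree $g$ on $L_\C$, and on the nearby lines it is cut out by binary forms of degree $g$ which depend holomorphically on the line.

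For real $\zeta\notin M$ the roots of this form are the $g$ numbers $e^{2is_j}$. Up to units, its extreme coefficients are $\sigma(\zeta)$ and $\overline{\sigma(\zeta)}$. Here $\sigma$ is a local equation of the divisor at the points $\theta=i\infty$, which is a holomorphic function on the cone $\zeta\cdot\zeta=0$ in $\C^{n+2}$. Therefore $e^{is}$ is a unit times $\sigma/\bar\sigma$. Since $M$ has codimension $n+1>2$ in $\Lambda$, a partition of unity gives
\[
s=2\im G+\text{a smooth function},
\]
where locally $G-\log\sigma$ is smooth near $M$, and $G$ is smooth elsewhere.

Let $\mathcal C$ be the Casimir operator of $\SO(n+2)$, with eigenvalue $\ell(\ell+n)$ on $\mathcal H_\ell$. Let $E$ generate $\zeta\mapsto e^{i\theta}\zeta$, normalized as the Euler operator on holomorphic functions. Then $\mathcal C-E(E+n)$ annihilates the holomorphic functions on the cone. It annihilates $\log\sigma$ also as a distribution, because the singularity is logarithmic and of codimension greater than two. So it maps $G$ to a smooth function, and $\mathcal C-E(E-n)$ does the same for $\bar G$. On functions of type $(\ell,k)$ under $\SO(n+2)\times\SO(2)$ with $|k|<\ell$, both operators act by positive integers. Hence these components of $s$ decay rapidly.

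Put $\beta(u)=\lfloor u/2\pi\rfloor-u/2\pi+\frac12=\sum_{k\neq0}e^{iku}/2\pi ik$ and $f(x,\theta)=\sum_j\beta(\theta-d_j(x))$. Consider the equivariant transform
\[
\mathcal Xf(\zeta)=\int_0^{2\pi}f(\gamma_\zeta(\theta),\theta)\,d\theta.
\]
By monotonicity, $\mathcal Xf$ equals $-s$ plus an $\SO(2)$-invariant function. For $k=\ell-2r$, the Funk--Hecke formula shows that $\mathcal X^*\mathcal X$ acts on $\mathcal H_\ell\,e^{\pm ik\theta}$ by a fixed multiple of the $k$-th Fourier coefficient of the normalized Gegenbauer polynomial. This coefficient is
\[
\frac{(g)_r\,(g)_{\ell-r}\,\ell!}{r!\,(\ell-r)!\,(2g)_\ell}\ge\mathrm{const}\cdot\ell^{-g}.
\]
The coefficient of $e^{-ik\theta}$ in $f$ is $-p_k/2\pi ik$, and the lemma follows.
\end{proof}

\begin{lemma}\label{exact}
The function $p_k$ is a polynomial of degree at most $k$.
\end{lemma}

\begin{proof}
Fix $r\ge1$, and let $\ell>2r$ and $\psi\in\mathcal H_\ell$. The Jacobian of $(\zeta,\theta)\mapsto\gamma_\zeta(\theta)$ is $\mathcal J=\prod_{j=1}^g(\cos\theta-\cot\theta_j\sin\theta)^2$. It is nonnegative, since the multiplicities are even. Hence
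\[
I_\ell(\psi):=\int_{\Sph^{n+1}}\psi\,p_{\ell-2r}
=2^{-\ell}\int_M\int_0^{2\pi}\psi(\zeta+e^{2i\theta}\bar\zeta)\,e^{-2ir\theta}\mathcal J\,d\theta .
\]
As $\mathcal J$ is a trigonometric polynomial of degree $2g$, the inner integral is a combination of derivatives of $\psi$ at $\zeta$ of order at most $r+g$. The coefficients do not depend on $\ell$.

We express these derivatives through $\psi|_M$. Near a point of the cone write $\psi=\sum_a(\zeta\cdot\zeta)^a\psi_a$, where $\psi_a$ is homogeneous of degree $\ell-2a$ and independent of a suitable null coordinate. Harmonicity means $2a(n+2\ell-2a)\psi_a=-\Delta\psi_{a-1}$, and the factor is nonzero for $1\le a\le r+g$. Moreover $\zeta$ and $d\zeta(TM)$ span the tangent space of the cone over $\C$. Euler's relation, a partition of unity and integration by parts therefore give
\[
I_\ell(\psi)=2^{-\ell}R(\ell)^{-1}\int_M\sum_{a=0}^d\ell^a\varphi_a\,\psi(\zeta),
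\]
with a polynomial $R$ and smooth functions $\varphi_a$ on $M$ which are independent of $\ell$ and $\psi$.

Suppose that $\varphi_d(\zeta_0)\neq0$ for some $\zeta_0\in M$. Take $\psi(x)=(\bar\zeta_0\cdot x)^\ell$, which is bounded by $1$ on the sphere, and put $u=\bar\zeta_0\cdot\zeta/2$. By Lemma~\ref{decay} the sum $\sum_\ell\ell^gR(\ell)I_\ell(\psi)\,\epsilon^\ell$ stays bounded as $\epsilon\uparrow1$. On $M$ we have $|u|\le1$, and $u=1$ only at $\zeta_0$. So the complement of a neighbourhood of $\zeta_0$ contributes a bounded amount. At $\zeta_0$ we have $du=0$, and $|u|$ has a nondegenerate maximum. By Laplace's method a small neighbourhood contributes terms asymptotic to a nonzero multiple of $\ell^d\epsilon^\ell$, whose sum is unbounded.

This contradiction shows successively that all $\varphi_a$ vanish. Hence $I_\ell=0$ for all $\ell>2r$.
\end{proof}

\begin{proposition}\label{poly}
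The wave front $W\subset Q$ is the zero set of a real form $P$ of degree $g$. The function $1/P$ satisfies the conformally invariant wave equation of $Q$.
\end{proposition}

\begin{proof}
By Lemma~\ref{exact}, the $k$-th elementary symmetric function $\varepsilon_k$ of the $e^{id_j}$ is a polynomial of degree at most $k$ and parity $(-1)^k$. The polynomial $\varepsilon_{2g}$ has modulus one and is thus constant. Furthermore $\varepsilon_{2g-k}=\varepsilon_{2g}\bar\varepsilon_k$. So a constant multiple of $z^{-g}\prod_j(z-e^{id_j(x)})$ is the restriction of a real form $P$ of degree $g$. Counting zeros on the circles $x=\mathrm{const}$ shows that no form of lower degree vanishes on $W$ unless it vanishes on $Q$. Since $W$ is the analytic image of a connected manifold, its ideal is $(P,q)$.

As $W$ is a null hypersurface, $\phi=\nabla P$ maps each $L$ to itself, and $\la\phi,\phi\ra\equiv PR$ modulo $q$ for some form $R$ of degree $g-2$. Let $H$ be the Hessian of $P$ at $k\in L$. Then $Hk=(g-1)\phi$ and $2H\phi\equiv R\phi$ modulo $k$. So $H$ has trace $R/2$ on $L$, and by symmetry also on $V/L^\perp$.

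Differentiating $\phi(k)\in L$ along $D_i$, we see from (a) that $H$ acts on $D_i\subset L^\perp/L$ by $\mu_i=[\phi(k),K_i]/[k,K_i]$, and that $\phi(K_i)\in\R K_i$. Hence $\phi|_L$ is the sum of a radial field $\Theta(k)k$ and a multiple of the Hamiltonian field of $\prod_i[k,K_i]$. For the first summand both $\sum\mu_i$ and the divergence equal $g\Theta$, and for the second both vanish. Thus $\sum\mu_i=R/2$.

It follows that $\Delta P=R+2\sum\mu_i=2R$ on $W$. For reasons of degree this holds modulo $q$. Consequently $\Delta(1/P)=0$ on the cone $q=0$. Since $1/P$ is homogeneous of degree $-n/2$ and $\dim Q=n+2$, this is the ambient form of the wave equation.
\end{proof}

\subsection{Linearity of the eigenvalues}\label{s14}
We identify $N_0$ with the Hermitian $2\times2$ matrices, so that its real null vectors are $\pm a\otimes\bar a$ with $a\in\C^2$.

\begin{theorem}\label{linear}
For every $K\in Z_i$ the eigenvalues $\lambda_j(w)$ of $A_w$ are restrictions of linear functions to the null cone. The two isotropic lines in each complexified eigenspace depend rationally on $w$. For $K\in Z_1$, one of the isotropic lines in $dK(D_2)\otimes\C$ is spanned by a polynomial $\chi(a)$ of degree $g/2$ which does not involve $\bar a$.
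\end{theorem}

The point is that the cohomology of $M$ extends to the complex wave front. Let $Y=\{x\cdot x=1\}\times\C^*$ be the complexification of $\Sph^{n+1}\times\Sph^1$ and $W_\C=\{P=0\}\subset Y$. Let $IC$ be the intersection complex of $W_\C$ with complex coefficients, placed in degree zero at smooth points.

\begin{lemma}\label{ih}
Restriction to $W$ gives an isomorphism $IH^2(W_\C)\cong H^2(M;\C)$.
\end{lemma}

\begin{proof}
The $\mathcal D_Y$-module generated by $1/P$ is regular holonomic. By Proposition~\ref{poly} its characteristic variety consists of null covectors. Since $1/P$ has a pole along $W_\C$, the simple constituents of $IC$ correspond to composition factors of this module under the Riemann--Hilbert correspondence \cite{htt}. So the microsupport of $IC$ consists of null covectors \cite[Theorem 11.3.3]{ks}.

The function $\rho=x\cdot\bar x$ is proper on $W_\C$, because the extreme coefficients of $P$ as a Laurent polynomial in $z$ are constant. Its minimum set $\rho=1$ is $W$. Its complex differential has square $1-\rho^2$, so it avoids the microsupport where $\rho>1$. By the microlocal Morse lemma \cite[Corollary 5.4.19]{ks} the cohomology of $IC$ on $\{\rho<c\}$ does not depend on $c>1$. Thus $IH^*(W_\C)=H^*(W,IC|_W)$.

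Near $W$ the only singularities are those of \eqref{node}, with transversal section $\{a\otimes a'\}$. The orientation of $D_i$ selects one of the two rulings, and recording $[a]\in\PP^1$ defines a small resolution near $W$. The preimage of the real cone is $\PP^1\times\R$, so that of $W$ is $M\times\Sph^1$. Hence $H^2(W,IC|_W)=H^2(M\times\Sph^1)=H^2(M)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{linear}]
Let $Z^\circ$ be the Zariski open part of the singular locus of $W_\C$ along which $W_\C$ has the form \eqref{node}. There the second cohomology sheaf of $IC$ is a local system of rank one. A ruling of the transversal cone determines a generator, and the other ruling determines its negative. By Lemma~\ref{ih}, every $c\in H^2(M)$ defines a section whose value along $Z_j$ is $\pm\la c,b_j\ra$. By Lemma~\ref{roots}, $b_j\neq0$, and $b_j\ne\pm b_k$ for $j\not\equiv k$ modulo $g$. So no path in $Z^\circ$ joins $Z_j$ to $Z_k$, and no path from $Z_j$ to $\pm Z_j$ exchanges the rulings.

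Now continue $\lambda_j(w)$ along a generic loop in the complex null cone. The point $K_j=w+\lambda_j(w)K$ describes a path which lifts to $Z^\circ$. Hence $\lambda_j$ returns to itself. It is thus rational, homogeneous of degree one, and integral over the coordinate ring of the cone. This ring is normal, so $\lambda_j$ is linear. The two isotropic lines in $D_j\otimes\C$ correspond to the two rulings through $L$ of the cone at $K_j$. They are therefore single-valued too, and hence rational.

Let $i=1$ and $j=2$. Span one of the two lines by a vector $\chi(a,\bar a)$ of coprime polynomials of bidegree $(p,p')$. Then
\[
\prod_{k\neq1,2}(A_w-\lambda_k(w))=h\cdot(\chi\otimes\bar\chi+\bar\chi\otimes\chi),\qquad w=a\otimes\bar a,
\]
with a polynomial $h$. So $p+p'\le g-2$, and $\chi$ has no zeros for $a\neq0$. By \eqref{cartan} the Euler number is $|p-p'|=g/2$. For $g=4$ and $g=6$ this forces $pp'=0$.
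\end{proof}

\section{Classification of Dupin hypersurfaces with $m=2$}\label{s2}

In Subsection~\ref{s21} we turn Theorem~\ref{linear} into a complex structure on $M$. In Subsection~\ref{s22} we identify one of the $Z_i$ with a linear image of a Grassmannian. This image is described by a four-form, which is determined in Subsection~\ref{s23}.

\subsection{The flag manifold}\label{s21}
Let $G$ be the complex simple group of Lemma~\ref{roots}, $B$ a Borel subgroup and $\mathfrak n$ its nilradical, so that $\dim\mathfrak n=g$. The next result should be compared with the characterization of flag manifolds among Fano manifolds in \cite{osww}.

\begin{proposition}\label{flag}
There is an analytic diffeomorphism $M\cong G/B$ which maps the leaves of $D_1$ and $D_2$ conformally onto the fibres of the two $\PP^1$-bundles.
\end{proposition}

\begin{proof}
Trivialize $N(K)/K$ locally over $Z_1$ and let $a$ be an affine coordinate on the leaves. The normal connection acts by M\"obius transformations. So the horizontal lift of a complex tangent vector $y$ is
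\[
y+f_y(a)\,\partial_a+f'_y(\bar a)\,\partial_{\bar a},
\]
with polynomials $f_y,f'_y$ which depend linearly on $y$. Let $E_1=\partial_a$, and let $E_2$ be the lift of the vector $\chi(a)$ of Theorem~\ref{linear}. Then $E_i$ spans an isotropic line field $T_i\subset D_i\otimes\C$, and
\begin{equation}\label{serre}
[\bar E_1,E_2]\in\bar T_1,\qquad(\operatorname{ad}E_1)^{g/2+1}E_2\in T_1.
\end{equation}
By the conjugate of the first relation, $dK_2(T_1)$ is a holomorphic line bundle along each leaf of $D_2$. By \eqref{cartan} it is spanned by a linear polynomial. The same computation over $Z_2$ therefore gives $(\operatorname{ad}E_2)^2E_1\in T_2$, after rescaling $E_1$ and $E_2$.

Let $\mathcal T$ be the module of complex vector fields generated by the iterated brackets of $E_1$ and $E_2$, filtered by length. The associated graded Lie algebra satisfies the Serre relations, which are defining relations of $\mathfrak n$. So $\mathcal T$ is locally generated by $g$ fields. Since $[T_i,\bar T_j]\subset T_i+\bar T_j$ for all $i,j\in\{1,2\}$, the Jacobi identity gives
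\begin{equation}\label{hol}
[T_i,\bar{\mathcal T}]\subset T_i+\bar{\mathcal T},\qquad[\mathcal T,\bar{\mathcal T}]\subset\mathcal T+\bar{\mathcal T}.
\end{equation}
By Lemma~\ref{roots} the analytic distribution $D_1+D_2$ has only one orbit. By Nagano's theorem \cite{na} it is bracket generating at every point. Hence $\mathcal T+\bar{\mathcal T}$ has rank $2g$ everywhere, and $\mathcal T$ is the $(1,0)$-bundle of an integrable complex structure. By \eqref{hol} the $T_i$ are holomorphic, and the symbol algebra of $T_1\oplus T_2$ is $\mathfrak n$ at every point.

Such a pair of line fields has a canonical holomorphic Cartan connection of type $(G,B)$. If its curvature is not zero, the lowest homogeneous component yields a nonzero holomorphic section of some $T_1^{-\alpha}\otimes T_2^{-\beta}$ with $\alpha+\beta>0$, see \cite[Section 3.1]{cs}. The Chern classes of $T_1,T_2$ are simple roots, as each $T_i$ has negative degree on the leaves of the other. A combination of simple roots with positive sum of coefficients is positive on some simple coroot. So the bundle has negative degree on the leaves of $D_1$ or of $D_2$, and it has no nonzero section.

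The connection is thus flat. As $M$ is compact and simply connected, the developing map is an isomorphism onto $G/B$.
\end{proof}

\subsection{The Grassmannian}\label{s22}
Put $(K,J)=(K_2,K_1)$ if $g=6$ and $(K,J)=(K_1,K_2)$ if $g=4$. Let $Z$ be the leaf space of $K$, and let $d=g+1$. By Proposition~\ref{flag}, $Z$ is the quadric $\{\psi\cdot\psi=0\}\subset\PP(\C^d)$, and the leaves of $J$ project to lines in $Z$. We call these lines \emph{special}.

\begin{lemma}\label{herm}
There is a Hermitian map $K:\C^d\times\C^d\to V\otimes\C$, linear in the first argument, such that the curvature sphere at $[\psi]\in Z$ is $K(\psi,\psi)$.
\end{lemma}

\begin{proof}
Along a leaf of $J$ we have $K=w+\lambda(w)J$ with $\lambda$ linear. So on each special line $y$ the map $K$ is given by an injective linear map on $y\otimes\bar y$, which depends analytically on $y$.

We complexify, regarding $\psi$ and $\bar\psi$ as independent variables, and likewise $y$ and $\bar y$. The linear maps just found extend $K$ holomorphically to all pairs of flags whose lines lie near the diagonal. By analytic continuation this extension depends only on the two points. For fixed second argument, $K$ is therefore a holomorphic map to $\PP(V\otimes\C)$ on a neighbourhood of a whole line in $Z$, and it has degree one on this line.

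By a theorem of Chow \cite{ch}, a meromorphic function on a connected neighbourhood of a line in a smooth quadric of dimension at least three is rational. So $K$ is given by linear forms in each argument separately. It is then a rational map of bidegree $(1,1)$. Being real on the diagonal, it is Hermitian after multiplication by a constant.
\end{proof}

For $x\in V$ consider the Hermitian form $k_x=\la x,K(\cdot,\cdot)\ra$.

\begin{lemma}\label{kernel}
If $[\psi]\in Z$ and $x\in N(K(\psi,\psi))$, then $\psi\in\ker k_x$. In particular $S_x$ is a Hermitian form on $T_{[\psi]}Z$.
\end{lemma}

\begin{proof}
The curvature spheres $x=K_j\neq K$ at the points over $[\psi]$ span $N(K)$, so it suffices to treat these. Write $k_x(\eta,\psi)=\eta\cdot A\psi$ with $A$ antilinear. The vector $x$ is normal to $Z$ along the whole leaf of $K_j$. So along this leaf $A\psi=\mu\psi$. Then $|\mu|^2$ is an eigenvalue of $A^2$ and hence constant.

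If $\mu\ne0$, the condition $\mu>0$ would reduce the structure group of the tautological bundle along the leaf to $\R^*$. But by Lemma~\ref{roots} the class of the leaf in $H_2(Z)$ is not zero. Thus $\mu=0$.
\end{proof}

\begin{proposition}\label{grass}
The quadric $Z$ can be identified with the Grassmannian of oriented planes in a Euclidean space $\R^d$ in such a way that $K=e+\pi(u\wedge v)$. Here $\la e,e\ra=-1$, the map $\pi:\Lambda^2\R^d\to e^\perp$ is linear, and $\la\pi X,\pi X\ra=|X|^2+\Psi(X\wedge X)$ for a four-form $\Psi$.
\end{proposition}

\begin{proof}
Let $\psi$ be isotropic. By Lemma~\ref{kernel} the space $U_\psi=K(\C^d,\psi)$ is orthogonal to $N(K)$, so it lies in the complexified tangent space of the cone over $Z$. Polarizing $\la K(\psi,\psi),K(\eta,\psi)\ra=0$ shows that $U_\psi$ is isotropic. Hence $\dim U_\psi\le d-1$. As $K$ is an immersion, $K(\cdot,\psi)$ is injective on $\psi^\perp$. Its kernel is thus a line complementary to $\psi^\perp$.

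These lines vary antiholomorphically and form a bundle topologically isomorphic to $\C^d/\psi^\perp=\mathcal O(1)$. So the kernel is spanned by $\sigma\psi$ for an antilinear map $\sigma$ of $\C^d$, and $\sigma\psi\cdot\psi\ne0$ on $Z$. For some $e\in V\otimes\C$ we get
\begin{equation}\label{sym}
K(\psi,\sigma\psi)=(\psi\cdot\psi)\,e\qquad\text{for all }\psi\in\C^d.
\end{equation}

Suppose that $\sigma\psi_0=0$ with $\psi_0\neq0$. The kernel of $\sigma$ contains no isotropic vector, so $\sigma$ has rank $d-1$, and $e=0$. Polarizing \eqref{sym} shows that $K(\psi_0,\cdot)$ vanishes on the image of $\sigma$ and hence has rank at most one. Its image lies in $U_\psi$ for generic $[\psi]\in Z$. It is therefore orthogonal to $W$ and so is zero. Then $\sigma\psi\in\C\psi_0$ for all $[\psi]\in Z$, which is impossible. Thus $\sigma$ is invertible, and
\[
B(\eta,\xi):=K(\eta,\sigma\xi)=(\eta\cdot\xi)\,e+\pi'(\eta\wedge\xi)
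\]
with a linear map $\pi'$.

Since the $U_\psi$ and their conjugates are isotropic, we have $q(K(\eta,\psi))=c\,(\eta\cdot\eta)\overline{(\psi\cdot\psi)}$ for a constant $c$. Suppose that $c=0$. Then $e$ is orthogonal to all values of $B$. So $q\circ\pi'$ vanishes on decomposable bivectors and is given by a four-form. On the tangent space $\C^2\otimes\C^{d-2}$ of the complex Grassmannian it induces a tensor product of two skew forms. This is degenerate because $d$ is odd, whereas the metric of $Z$ has rank $2(d-2)$. Hence $c\neq0$.

Applying $q$ to \eqref{sym} now shows that $\sigma$ preserves the isotropic cone. For isotropic $\psi$ both $\psi$ and $\sigma^2\psi$ lie in the kernel of $K(\cdot,\sigma\psi)$. So $\sigma^2$ is a scalar, which is positive as $d$ is odd. After rescaling, $\sigma$ is the conjugation of a real form $\R^d$ on which the product is real. Since $\sigma\psi\cdot\psi\ne0$ on $Z$, we may take the product to be positive definite.

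Evaluating at $\psi=(u+iv)/\sqrt2$ gives $K=e+\pi(u\wedge v)$ with $e$ and $\pi$ real. This vector is null for both orientations of the plane. Hence $e\perp\operatorname{im}\pi$, and $q(\pi X)+q(e)|X|^2$ vanishes on decomposable $X$, so it is given by a four-form. A four-form has trace zero on the tangent spaces of the Grassmannian. As $Z$ is spacelike, $q(e)<0$, and we normalize $q(e)=-1$.
\end{proof}

If $g=4$, then $\Psi=t\,dx_1\wedge\dots\wedge dx_4$ with $t\ge0$ in suitable coordinates. Since $Z$ is spacelike, $t<1$. Thus $M$ is Lie equivalent to $M_t$.

\subsection{The four-form for $g=6$}\label{s23}
We keep the bilinear map $B$ of the last proof, where now $\pi'=\pm i\pi$. The group $G=\Gtwo^\C$ preserves a cross product on $\C^7$, which need not be real. The special lines through $[\psi]$ are the lines through $[\psi]$ in the projectivization of the isotropic $3$-space $\mathcal A_\psi=\{\delta:\psi\times\delta=0\}$.

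\begin{lemma}\label{hyper}
If $c_j$ is a short root, then $Z_j\subset e_j^\perp$ for a timelike vector $e_j$.
\end{lemma}

\begin{proof}
Proposition~\ref{grass} applies to each long root. We choose the one orthogonal to $c_j$. Then $c_j$ generates $H^2(Z)$, so a leaf of $K_j$ has degree $\pm2$ in $Z$. By Lemma~\ref{kernel} it lies in $\PP(\ker k_x)$ for $x=K_j$. We have $k_x=\la x,e\ra+iX$ with $X$ real and skew. If $\la x,e\ra\neq0$, the kernel is isotropic, and by (d) it has dimension two. The leaf would then be a line, a contradiction. So we can take $e_j=e$.
\end{proof}

\begin{lemma}\label{su3}
The form $\Psi$ is invariant under a standard subgroup $\SU(3)\subset\SO(7)$.
\end{lemma}

\begin{proof}
Fix $[\psi]\in Z$ and a point of $M$ over it, with special line $y$. The form $\la J,B(\cdot,\cdot)\ra$ is skew on $\mathcal A_\psi$. By Lemma~\ref{kernel} its kernel contains the plane $y$. Hence
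\[
J\perp B(\mathcal A_\psi,\mathcal A_\psi),\qquad J\perp e_1.
\]
The space $\mathcal A_\psi$ depends holomorphically on $\psi$. So $dJ(Y)$ satisfies the same two relations whenever $Y$ projects to $T^{0,1}Z$.

By Lemma~\ref{kernel} and (d), each $D_j\otimes\C$ with $j\ne1,2$ contains such a $Y\neq0$. By (a), $dK(Y)$ lies in $\Span(J,dJ(Y))$ modulo $K$. These four vectors span the orthogonal complement in $T^{0,1}Z$ of the direction of $y$. As $y$ varies they span $T^{0,1}Z$. So the six-dimensional space $B(\psi,\C^7)$ contains a hyperplane which is orthogonal to both $B(\mathcal A_\psi,\mathcal A_\psi)$ and $e_1$. Note that $\la K,e_1\ra\ne0$, since $L\not\subset e_1^\perp$.

Let $\Theta(\psi)$ be the $G$-equivariant generator of $\Lambda^3\mathcal A_\psi$, which is quadratic in $\psi$. Define a quadratic vector field $v_\Psi$ on the cone by $v_\Psi(\psi)\cdot\xi=\Psi(\Theta(\psi)\wedge\xi)$. For $\delta,\delta'\in\mathcal A_\psi$ we have
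\[
\la B(\psi,\xi),B(\delta,\delta')\ra=-\Psi(\psi,\xi,\delta,\delta'),\qquad
\la B(\psi,\xi),e_1\ra=(\kappa\psi+C\psi)\cdot\xi,
\]
with a scalar $\kappa$ and a skew matrix $C$. We have just seen that the first functional of $\xi$ is a multiple of the second. As $\kappa+C$ has rank at least two, the factor has no poles, and
\[
v_\Psi(\psi)=(u\cdot\psi)(\kappa\psi+C\psi)
\]
for some $u\in\C^7$.

We claim that $v_\Psi$ is invariant under the stabilizer $G_u$, and may assume $u\ne0$. Since $v_\Psi(\psi)\perp\mathcal A_\psi$, the form $C$ vanishes on all special lines. These span $\mathfrak g_2\subset\Lambda^2\C^7$, so $C\psi=w\times\psi$ for some $w$. The $G$-module $\Lambda^4\C^7=\mathbf1\oplus\mathbf7\oplus\mathbf{27}$ does not contain $\mathfrak g_2$. On the other hand, the equivariant map which sends a matrix $h$ to the field $h\psi\times\psi$ is nonzero on $\mathfrak g_2$, because $G$ is transitive on $Z$. So the $\mathfrak g_2$-component of $u\wedge w$ vanishes. The nonzero elements of $\mathfrak g_2^\perp$ have rank at least four. Thus $w\in\C u$, which proves the claim.

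The equivariant map $\Psi\mapsto v_\Psi$ is nonzero on $\mathbf{27}$. Indeed, for a highest weight vector $\psi$ and a zero weight vector $\xi$, the product $\Theta(\psi)\wedge\xi$ is a highest weight vector of $\mathbf{27}$. It is nonzero on $\mathbf7$ as well. This summand consists of the forms $\alpha\wedge\varphi$, where $\varphi$ is the invariant three-form, and $\delta\times\delta'$ is a nonzero multiple of $\psi$ for a basis $\psi,\delta,\delta'$ of $\mathcal A_\psi$. Consequently $\Psi$ is invariant under $G_u$.

Since $\Psi$ is real, its stabilizer in $\mathfrak{so}(7,\C)$ is the complexification of a compact algebra $\mathfrak h$. If $u=0$ or $u\cdot u\neq0$, then $\mathfrak h_\C$ contains a standard $\mathfrak{sl}(3,\C)$, and the lemma follows. Otherwise $G_u$ has dimension eight and its unipotent radical fixes only the line $\C u$. Then $\mathfrak h$ acts irreducibly, so it is $\mathfrak g_2$ or $\mathfrak{so}(7)$, and the lemma follows again.
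\end{proof}

\begin{proof}[Proof of the theorem]
It remains to treat $g=6$. By Lemma~\ref{su3} and a change of the phase of $\Omega$,
\[
\Psi=\tfrac a2\,\omega\wedge\omega+b\,\re\Omega\wedge dx_7,\qquad b\ge0.
\]
We have $\Lambda^2\R^7=\mathfrak{su}(3)\oplus\R\omega\oplus(\R^6\oplus\R^6)$. On these summands the form $|X|^2+\Psi(X\wedge X)$ is given by
\begin{equation}\label{eig}
1-a,\qquad1+2a,\qquad\begin{pmatrix}1+a&\sqrt2\,b\\ \sqrt2\,b&1\end{pmatrix}\otimes1_6 .
\end{equation}
It is induced from $e^\perp\cong\R^{14,1}$. Hence $a\le1$, the last block is positive semidefinite, and either $a=1$ or $2b^2=1+a$.

Every bivector of rank four is tangent to the Grassmannian at some point, so it cannot lie in the kernel. This excludes $a=\pm1$. So $2b^2=1+a$, and the first and last summands provide $14$ positive directions. Therefore $1+2a\le0$. Writing $1+2a=-t^2$ we obtain $\Psi=\Psi_t$ with $0\le t<1$. The map $\pi$ is determined by $\Psi$ up to an isometry of $e^\perp$, so $M$ is Lie equivalent to $M_t$. The remaining assertions are proved in the Appendix.
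\end{proof}

\begin{corollary}
Every compact, connected, embedded hypersurface with $(g,m)=(6,2)$ is diffeomorphic to $\Gtwo/T^2$. If it is isoparametric, then it is homogeneous.
\end{corollary}

\begin{proof}
The first statement is contained in Proposition~\ref{flag}. An isoparametric hypersurface is Lie equivalent to $M_0$. For both hypersurfaces the normals of the hyperplanes which contain the $Z_i$ span the plane $0\oplus\C\subset V$. The equivalence preserves this plane, so it is an isometry followed by a parallel transformation.
\end{proof}

\appendix
\section{The hypersurfaces $M_t$}

For $g=6$ the form $\Psi_t$ is $\frac{1+t^2}2$ times a convex combination of the calibrations $\pm\frac12\omega\wedge\omega\pm\re\Omega\wedge dx_7$. So for both values of $g$ its comass is less than one, and $Z(t)$ is spacelike. The map $\pi_t$ exists, for $g=6$ by \eqref{eig}. For $t=0$ we get a singular orbit of the adjoint representation of $\SO(5)$ or $\Gtwo$, so $M_0$ is the homogeneous example.

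Write $\la x,e+\pi_t(u\wedge v)\ra=\lambda+\la X,u\wedge v\ra$. If $x$ is normal to $Z(t)$ at $u\wedge v$, then the Hermitian matrix $\lambda+iX$ annihilates $u+iv$, with a suitable sign convention. Moreover $S_x$ is a multiple of its restriction to $\{u,v\}^\perp\otimes\C$. Hence all curvature spheres of $M_t$ have even multiplicity, and we have to show that they are distinct.

\subsection{The case $g=4$}
The restriction of $\lambda+iX$ to $\C^3$ has eigenvalues $\lambda$ and $\lambda\pm|X'|$, where $X'$ is the restriction of $X$. If two of them vanish, then $x\perp Z(t)$, so $x$ is timelike and not a curvature sphere. Since $Z(t)$ is embedded in a sphere $\Sph^9$, a thin tube around it is the required hypersurface.

For $x=K$ the norm $|X'|$ takes all values in $[0,t]$. Parametrize a line of $M_t$ by $w+\lambda K$ with $w\perp e$. The curvature spheres are given by $\lambda=0$, $\lambda=\infty$ and two values of opposite signs. The modulus of their ratio ranges over $[\frac{1-t}{1+t},\frac{1+t}{1-t}]$. This cross ratio is a Lie invariant. It determines $t$, and it is constant only for $t=0$.

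\subsection{The case $g=6$}
Let $0<t<1$. Then $Z(t)$ spans $V$. The curvature spheres of an isoparametric hypersurface lie in hyperplanes, so $M_t$ is not Lie equivalent to one.

Put $b=\frac12\sqrt{1-t^2}$ and $\tan\delta=t/\sqrt3$, so that $0<\delta<\pi/6$. By \eqref{eig} the points of the Lie quadric are given by
\[
\lambda=\cos\theta,\qquad X=i\Big(\frac{\xi}{\cos\delta}+\tan\delta\sin\theta\Big)+b\,v\lrcorner\re\Omega+v\wedge dx_7,\qquad\tfrac23\tr\xi^2+|v|^2=1,
\]
where $\xi$ is a traceless Hermitian $3\times3$ matrix and $v\in\C^3$. The wave front satisfies the $\SU(3)$-invariant sextic equation
\[
P:=16\cos^6\!\delta\;\lambda^{-1}\det(\lambda+iX)=0.
\]
On two slices $X$ splits into blocks. For $v=0$ we find
\begin{equation}\label{v0}
P=\big(\cos3(\theta+\delta)-4\det\xi\big)\big(\cos3(\theta-\delta)+4\det\xi\big).
\end{equation}
For $\xi=\operatorname{diag}(r,-\frac r2,-\frac r2)$ and $v\in\C\oplus0\oplus0$, let $h_1,h_2,h_2$ be the eigenvalues of the Hermitian matrix in the first summand of $X$. Then $\lambda^{-1}\det(\lambda+iX)=(\lambda^2-h_1^2-|v|^2)(\lambda^2-h_2^2-b^2|v|^2)^2$, which gives
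\begin{equation}\label{v1}
P=-\big(\sin3\theta+3r\sin\delta-4r^3\sin^3\delta\big)^2.
\end{equation}

For small $t$, continuity shows that $M_t$ is Lie equivalent to a hypersurface as in the theorem. So Lemma~\ref{hyper} applies. The vectors orthogonal to a short $Z_j$ form an $\SU(3)$-module of dimension at most five, and hence lie in the plane of the variable $\theta$. The reflection in $e_j$ fixes $Z_j$ and therefore preserves the wave front. By \eqref{v0} these three distinct reflections are the three which preserve $y=\sin3\theta$. Thus $P$ is a quadratic polynomial in $y$, and the coefficient of $y$ is an invariant cubic in $(\xi,v)$. Comparison with \eqref{v0} and \eqref{v1} gives
\[
P=-y^2-2\sin3\delta\;\Phi(\xi,v)\,y+P_0(\xi,v),\qquad\Phi=4\det\xi+\frac{3\sin\delta}{\sin3\delta}\,\la\xi v,v\ra .
\]
This identity is analytic in $t$ and so holds for all $t\in(0,1)$.

Let $r\in[0,1]$ be the largest eigenvalue of $\xi$. Then $4\det\xi\le r^3$ and $|v|^2\le1-r^2$. Since $3\sin\delta/\sin3\delta<\frac32$, we get $\Phi\le\frac12(3r-r^3)\le1$, and by symmetry $|\Phi|\le1$. So a double root $y$ satisfies $|y|\le\sin3\delta<1$. Consequently $P$ has no zero of order three or more as a function of $\theta$.

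At a curvature sphere of multiplicity at least four, the kernel of $\lambda+iX$ would have dimension at least three, and at least four if $\lambda=0$. Then $P$ would vanish to order three. Hence $M_t$ has six distinct curvature spheres everywhere.

Choose $\theta_0$ with $\sin3\delta<\sin3\theta_0<1$. The section $\theta=\theta_0$ avoids the singular points of $\{P=0\}$, and thus the curvature spheres. A smooth point lies on only one line of the wave front, and this line determines $u+iv$ as the kernel of its generic element. So the section embeds $M_t$ as a compact hypersurface of $\Sph^{13}$.

Finally, the argument which located the $e_j$ now applies for every $t\in(0,1)$, and the three hyperplanes $e_j^\perp$ determine $|y|$. By \eqref{v1} with $r=1$, the largest value below $1$ which $|y|$ takes at a singular point of the wave front is $\sin3\delta$. So $t$ is a Lie invariant.

\end{document}
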